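\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage{enumerate}
\usepackage{amssymb}

\def\real{\mathbb{R}}
\def\N{\mathcal{N}}
\def\Nt{\widetilde{\mathcal{N}}}
\def\test{\mathfrak{T}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title[The two weight weak type $(1,1)$ inequality]{The Muckenhoupt-Wheeden problem: a characterization of the two weight weak type $(1,1)$ inequality.}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Counterexamples of Reguera and Thiele on the line, and of Criado and Soria in higher dimensions, show that the two weight $A_1$ condition does not suffice for a Calder\'on-Zygmund operator to map $L^1(v)$ into $L^{1,\infty}(w)$. We determine what is missing. For every Calder\'on-Zygmund operator, in every dimension, an $A_1$ pair satisfies the weak type inequality if and only if a single testing condition over cubes holds. For the Hilbert, Beurling and vector Riesz transforms this characterizes the inequality among all pairs of weights. It follows that the Muckenhoupt-Wheeden conjecture becomes true when the maximal singular integral of $w$ is added to $Mw$. For homogeneous kernels and radial weights, the original conjecture holds exactly when the kernel is even.
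\end{abstract}

\maketitle

\section{Introduction and statements of results}

The subject of this paper is the weak type $(1,1)$ inequality with two weights for singular integrals. We write $M$ for the non-centered Hardy-Littlewood maximal operator over cubes, all cubes having sides parallel to the axes. A Calder\'on-Zygmund operator is a bounded linear operator $T$ on $L^2(\real^d)$ which, off the support of $f$, is given by $Tf(x)=\int K(x,y)f(y)\,dy$. The kernel satisfies $|K(x,y)|\leq C|x-y|^{-d}$ and, for some $0<\delta\leq1$,
\begin{equation}\label{kernel}
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\leq C\frac{|x-x'|^\delta}{|x-y|^{d+\delta}}\quad\mbox{if }2|x-x'|\leq|x-y|.
\end{equation}
We call $T$ classical if it is the principal value operator with kernel $\Omega(x-y)|x-y|^{-d}$, where $\Omega$ is homogeneous of degree $0$, and is $C^1$ with mean zero on the sphere. The transpose $T^t$ has kernel $K(y,x)$. For locally integrable $f$ we put
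\[
T_{r,s}f(x)=\int_{r<|x-y|\leq s}K(x,y)f(y)\,dy,\qquad T_\sharp f=\sup_{0<r<s<\infty}|T_{r,s}f|.
\]

\bigskip

Throughout, $w\geq0$ is a locally integrable function that does not vanish almost everywhere, and $w(E)=\int_Ew$. The second weight $v$ is any measurable function with values in $[0,\infty]$, and $0\cdot\infty=0$. We denote by $\|T\|_{v,w}$ the least $N\in[0,\infty]$ such that
\begin{equation}\label{weak}
w(\{|Tf|>\lambda\})\leq\frac N\lambda\int|f|\,v
\end{equation}
for all $\lambda>0$ and all bounded, compactly supported $f$ with $\int|f|v<\infty$. The pair $(w,v)$ is in $A_1$ if $Mw\leq Cv$ a.e., and $[w,v]$ is the infimum of such constants $C$.

\bigskip

For the maximal operator, (\ref{weak}) holds exactly for the $A_1$ pairs, by the inequality of C. Fefferman and E.M. Stein \cite{FS}. The corresponding problem for singular integrals goes back to the work of B. Muckenhoupt and R. Wheeden in the 1970's, see \cite{MW}. The answer attributed to them was that $A_1$ should again be sufficient.

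\begin{conjecture}\label{conj}
If $T$ is a Calder\'on-Zygmund operator, then $\|T\|_{Mw,w}\leq C$ with $C$ independent of $w$.
\end{conjecture}

This is false. It was disproved by M.C. Reguera \cite{R} for a dyadic model, by Reguera and C. Thiele \cite{RT} for the Hilbert transform, and by A. Criado and F. Soria \cite{CS} for every non-zero classical operator. On the positive side, $M$ has been replaced by larger maximal operators. C. P\'erez \cite{P} proved (\ref{weak}) with $v=M_{L(\log L)^\varepsilon}w$, and C. Domingo-Salazar, M. Lacey and G. Rey \cite{DLR} with $v=M_{L\log\log L(\log\log\log L)^{1+\varepsilon}}w$. M. Caldarelli, A. Lerner and S. Ombrosi \cite{CLO} showed that no Young function of size $o(t\log\log t)$ will do. Entropy versions can be found in \cite{Ra,RR}, and necessary conditions of $A_1$ type in \cite{CM}.

These results leave open the original question: which pairs satisfy (\ref{weak})? Testing characterizations are known in other two weight problems, for instance for the Hilbert transform on $L^2$ \cite{LSSU,L} and for weak type $(p,p)$ bounds of maximal truncations with $p>1$ \cite{LSU}. We are not aware of one for (\ref{weak}), even for the Hilbert transform with $v=Mw$.

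\bigskip

Our first result answers this question. For an $A_1$ pair, define
\[
v_*(x,r)=\essinf_{B(x,r)}v,\qquad \N g(x)=\sup_{0<r<s<\infty}\frac{|T^t_{r,s}g(x)|}{v_*(x,r)}.
\]
The operator $\N$ depends only on $T$ and $v$. For $0<q<\infty$ the testing constant is
\[
\test_q=\sup_Q\Bigl(\frac1{w(Q)}\int_Q\N(w\chi_Q)^q\,w\Bigr)^{1/q},
\]
where $Q$ runs over the cubes with $w(Q)>0$.

\begin{teo}\label{main}
Let $T$ be a Calder\'on-Zygmund operator in $\real^d$, or a finite vector of such operators, and let $0<q<\infty$. For every $A_1$ pair,
\begin{equation}\label{equiv}
[w,v]+\|T\|_{v,w}\ \sim\ [w,v]+\test_q.
\end{equation}
Suppose in addition that $|K(x,y)|\geq c|x-y|^{-d}$, as happens for the Hilbert transform, the Beurling transform and the vector of Riesz transforms. Then an arbitrary pair satisfies (\ref{weak}) with a finite constant if and only if
\[
Mw\leq Cv\ \mbox{ a.e.}\qquad\mbox{and}\qquad\int_Q\N(w\chi_Q)\,w\leq C\,w(Q)\ \mbox{ for all cubes }Q,
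\]
and in that case $\|T\|_{v,w}\sim[w,v]+\test_1$.
\end{teo}

No doubling or other side condition is imposed, and there is no dual testing condition. With $v=Mw$, the theorem describes for every $T$ the weights that satisfy Conjecture \ref{conj}.

\bigskip

The examples in \cite{RT,CS} are built from weights whose singular integral is much larger than their maximal function. The next theorem shows that nothing else can go wrong.

\begin{teo}\label{corrected}
For every Calder\'on-Zygmund operator $T$ and every weight $w$,
\[
w(\{|Tf|+T_\sharp f>\lambda\})\leq\frac C\lambda\int|f|\,\bigl(Mw+T^t_\sharp w\bigr),
\]
with $C$ independent of $w$.
\end{teo}

\bigskip

Two other inequalities have accompanied Conjecture \ref{conj}. With $v=Mw$ they are the dual conjecture of Lerner, Ombrosi and P\'erez \cite{LOP},
\begin{equation}\label{dual}
w(\{|T^tg|>\lambda v\})\leq\frac N\lambda\int|g|,
\end{equation}
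and the estimate of D. Cruz-Uribe and P\'erez \cite{CP},
\begin{equation}\label{cup}
\int|Tf|^pw\leq N^p\int|f|^p\Bigl(\frac vw\Bigr)^pw,\qquad 1<p<\infty,
\end{equation}
for $f$ vanishing where $w$ does. In \cite{CP}, (\ref{cup}) is derived by extrapolation, assuming the conjecture for all weights. Recently I. Rivera-R\'ios \cite{RR} obtained (\ref{dual}) for a given pair, assuming that all sparse operators satisfy (\ref{weak}) for that pair. We need only the given pair and the given operator, and the maximal forms of these inequalities turn out to be equivalent to (\ref{weak}).

\begin{teo}\label{equivalences}
Let $T$ be a Calder\'on-Zygmund operator, $(w,v)$ an $A_1$ pair and $1<p<\infty$. After adding $[w,v]$ to each of them, the following quantities are comparable:
\begin{enumerate}[i)]
\item $\|T\|_{v,w}$;
\item $\|T_\sharp\|_{v,w}$;
\item the norm of $\N:L^1(\real^d)\to L^{1,\infty}(w)$;
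\item the norm of $f\mapsto\N(fw)$ on $L^p(w)$.
\end{enumerate}
In particular, (\ref{dual}) and (\ref{cup}) hold with $N=C([w,v]+\|T\|_{v,w})$.
\end{teo}

\bigskip

The testing condition depends on the cancellation of the kernel, which conditions involving only maximal functions cannot detect. Our last result shows that this dependence is real.

\begin{teo}\label{radial}
Let $d\geq2$ and let $T$ be classical. Conjecture \ref{conj} holds for $T$ in the class of all radial weights if and only if $\Omega$ is even.
\end{teo}

Thus for radial weights the conjecture is true for the Beurling transform and false for the Riesz transforms. A different contrast between even and odd kernels was found by J. Mateu and J. Verdera \cite{MV}.

\bigskip

Our proofs use several tools from the non-homogeneous theory. From F. Nazarov, S. Treil and A. Volberg we take the Cotlar inequality and the covering argument of \cite{NTV1}, and the use of random grids \cite{NTV2}. From X. Tolsa \cite{T} we take the device of spreading mass over a doubling ball. The main new ingredients are a pointwise inequality that separates $f$ from $w$ in $\N(fw)$, and a random sampling argument for the necessity of the testing condition. The first has a complex analytic relative in the theorem of A. Poltoratski \cite{Po} on the maximal normalized Cauchy transform.

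\bigskip

Section 2 states the pointwise inequality and deduces the four theorems from it. Section 3 contains its proof, and Section 4 some comments. The constants $C,c>0$ depend only on $d$, on the kernel constants and the $L^2$ norm of $T$, and on $p$ or $q$ when these appear. We write $A\sim B$ if $cB\leq A\leq CB$. Balls are open, and $tB$ is the concentric dilate of a ball or cube $B$.

\section{Proofs of the Theorems.}

The statements are homogeneous in $v$, and trivial if $v=\infty$ a.e. Unless we say otherwise, we therefore assume that
\begin{equation}\label{normal}
Mw\leq v\ \mbox{ a.e.},\qquad |\{v<\infty\}|>0,
\end{equation}
and we write $\|T\|$ for $\|T\|_{v,w}$. Then $v$ is bounded away from zero on bounded sets, $w\leq v$ a.e., and $w(B(x,t))=O(t^d)$ as $t\to\infty$. Using a countable base of balls, one sees that almost every $y$ satisfies
\begin{equation}\label{regular}
v_*(y,r)\leq v(y)\quad\mbox{for all }r>0.
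\end{equation}

We will use the two maximal functions
\[
\Theta g(x,r)=\sup_{t\geq r}\frac1{t^d}\int_{B(x,t)}|g|,\qquad M_wg(x)=\sup_{t>0}\frac1{w(B(x,t))}\int_{B(x,t)}|g|.
\]
The second is defined on the support of the measure $w$. By the Besicovitch covering theorem, $M_w$ maps $L^1(\real^d)$ into $L^{1,\infty}(w)$. Hence $f\mapsto M_w(fw)$ is bounded on $L^2(w)$ and on $L^{2,\infty}(w)$, with dimensional constants. Clearly
\begin{equation}\label{theta}
\Theta w(x,r)\leq Cv_*(x,r),\qquad \Theta g(x,r)\leq\Theta w(x,r)\,M_wg(x).
\end{equation}
If $|x-y|\leq Cr$ and $r'\sim r$, the size and smoothness of $K$ give the standard estimates
\begin{equation}\label{move}
\int\bigl|K(z,x)\chi_{\{|z-x|>r\}}-K(z,y)\chi_{\{|z-y|>r'\}}\bigr|\,|g(z)|\,dz\leq C\,\Theta g(x,r)\leq C\,Mg(y).
\end{equation}

We also need smooth truncations. Let $\eta(t)=\min\{1,(t-1)_+\}$, and for $0<a<b$ put
\[
\phi_{x,a,b}(z)=K(z,x)\bigl(\eta(|z-x|/a)-\eta(|z-x|/b)\bigr).
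\]
This function is supported in $a\leq|z-x|\leq2b$, and
\begin{equation}\label{average}
\int\phi_{x,a,b}\,g=\int_1^2T^t_{\theta a,\theta b}\,g(x)\,d\theta.
\end{equation}
Moreover, for all $z,z'$,
\begin{equation}\label{holder}
|\phi_{x,a,b}(z)-\phi_{x,a,b}(z')|\leq C\frac{|z-z'|^\delta}{t^{d+\delta}},\qquad t=a+\min\{|z-x|,|z'-x|\}.
\end{equation}
Indeed, if $|z-z'|\geq t/10$ this follows from the size of $K$. Otherwise either both values vanish or (\ref{kernel}) applies.

\bigskip

We call a Calder\'on-Zygmund operator \emph{finite} if it is the integral operator of a kernel that vanishes unless $2^{-L}\leq|x-y|\leq2^L$, for some integer $L\geq1$. Such a kernel is bounded and uniformly continuous, and by (\ref{normal}) and (\ref{theta})
\begin{equation}\label{apriori}
\|T\|\leq CL,\qquad \N g\leq CL\,M_wg.
\end{equation}
These bounds will only be used qualitatively. No constant $C$ will depend on $L$. For finite operators we write $T^t_r=T^t_{r,\infty}$. Since $v_*(x,r)$ decreases with $r$,
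\[
\tfrac12\,\N g(x)\leq\sup_{r>0}\frac{|T^t_rg(x)|}{v_*(x,r)}\leq\N g(x),
\]
and the supremum can be restricted to rational $r$.

All four theorems rest on the following result, which we prove in the next section.

\begin{prop}\label{key}
Let $T$ be finite, assume (\ref{normal}), and let $f\in L^2(w)$.
\begin{enumerate}[a)]
\item There is a function $G\geq0$ with $\|G\|_{L^2(w)}\leq C\|f\|_{L^2(w)}$ such that
\[
\N(fw)\leq G\cdot(1+\N w)\qquad w\mbox{-a.e.}
\]
\item $\|\N(fw)\|_{L^2(w)}\leq C(1+\test_2)\|f\|_{L^2(w)}$.
\end{enumerate}
\end{prop}

\bigskip

We first reduce matters to finite operators. Given any $T$, let
\[
T^{(L)}=\int_1^2T_{\theta2^{-L},\,\theta2^{L-1}}\,d\theta.
\]
Recall that $T_\sharp$ is bounded on $L^2(\real^d)$ and that $|Tf|\leq T_\sharp f+C|f|$ a.e. (see \cite[Chapter I, \S7]{S}). The $T^{(L)}$ are thus finite Calder\'on-Zygmund operators with constants independent of $L$. Each $T^{(L)}_{r,s}$ is an average of truncations of $T$ to subintervals of $(r,s]$, and equals $T_{r,s}$ for large $L$. So, with the obvious notation,
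\begin{equation}\label{limit}
\N^{(L)}g\leq\N g,\qquad \N^{(L)}g\to\N g,\qquad T^{(L)}_\sharp f\to T_\sharp f\qquad\mbox{pointwise}.
\end{equation}

For a ball $B$ with $w(B)>0$, let $\widehat B=3^JB$, where $J\geq0$ is the least integer with $w(3^{J+1}B)\leq3^{d+1}w(3^JB)$. It exists because of the growth of $w$, and its minimality gives
\begin{equation}\label{doubling}
\sum_{j=0}^{J+1}\frac{w(3^jB)}{|3^jB|}\leq C\,\frac{w(\widehat B)}{|\widehat B|}.
\end{equation}

\begin{lemma}\label{cotlar}
One has $1+\|T\|\sim1+\|T_\sharp\|\sim1+\sup_L\|T^{(L)}\|$.
\end{lemma}

\begin{proof}
The main point is that $\|T_\sharp\|\leq C(1+\|T\|)$. Fix $f$ as in (\ref{weak}), $x\in\supp w$ and $B=B(x,r)$, and put $m=M_w(fv)(x)$. If $B'\subset B''$ are balls centered at $x$, then $v\geq c\,w(B'')/|B''|$ a.e. on $B''$, so that
\[
\int_{B'}|f|\leq Cm\,w(B')\frac{|B''|}{w(B'')}.
\]
The choice $B'=B''$ gives $\Theta f(x,r)\leq Cm$. The choice $B'=3^jB$, $B''=3\widehat B$ and (\ref{doubling}) give $\int_{3\widehat B\setminus B}|f(y)||x-y|^{-d}dy\leq Cm$. By (\ref{kernel}), for a.e. $z\in\widehat B$,
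\[
\Bigl|\int_{|x-y|>r}K(x,y)f(y)\,dy\Bigr|\leq Cm+|Tf(z)|+|T(f\chi_{3\widehat B})(z)|.
\]
Since $\int_{3\widehat B}|f|v\leq3^{d+1}m\,w(\widehat B)$, the last term is at most $C(1+\|T\|)m$ on a subset of $\widehat B$ with at least half of its $w$-measure. Taking square roots and averaging over that subset, we obtain
\[
T_\sharp f(x)\leq C(1+\|T\|)\,M_w(fv)(x)+C\bigl(M_w(|Tf|^{1/2}w)(x)\bigr)^2.
\]
The mapping properties of $M_w$ now prove our claim.

The bound $\|T\|\leq C(1+\|T_\sharp\|)$ follows from $|Tf|\leq T_\sharp f+C|f|$ and $w\leq v$. Finally, $\|T^{(L)}\|\leq\|T_\sharp\|\leq\sup_L\|T^{(L)}_\sharp\|$ by (\ref{limit}), and the claim applies to each $T^{(L)}$.
\end{proof}

\bigskip

The next lemma passes from $L^2$ to the endpoint.

\begin{lemma}\label{cover}
Let $T$ be finite and let $D$ be the norm of $f\mapsto\N(fw)$ on $L^2(w)$. Then both $\|T\|$ and the norm of $\N:L^1(\real^d)\to L^{1,\infty}(w)$ are at most $C(1+D)$.
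\end{lemma}

\begin{proof}
Both parts use the following construction from \cite{NTV1}. Let finitely many points $y_j$ and numbers $m_j>0$ be given, with $m=\sum m_j$, and let $\lambda>0$. We will want to bound the $w$-measure of a set by $Cm/\lambda$, so we may assume that $w(\real^d)>m/\lambda$. By continuity we can then choose successively balls $B_j=B(y_j,r_j)$ such that the disjoint sets $E_j=B_j\setminus\bigcup_{i<j}B_i$ satisfy $w(E_j)=m_j/\lambda$. The set $E=\bigcup E_j=\bigcup B_j$ has $w(E)=m/\lambda$.

\medskip

To estimate $\|T\|$, take $f$ as in (\ref{weak}) and a grid of small cubes $R_j$. Put $\alpha_j=\int_{R_j}f$ and keep the cubes with $\alpha_j\neq0$. Choose $y_j\in R_j$ satisfying (\ref{regular}) and $0<|\alpha_j|v(y_j)\leq2\int_{R_j}|f|v$. As the mesh tends to zero, $V=\sum\alpha_jK(\cdot,y_j)$ tends to $Tf$ uniformly, so it is enough to estimate $V$. We apply the construction with $m_j=|\alpha_j|v(y_j)$ and set
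\[
U(z)=\sum_j\frac{\alpha_j}{w(E_j)}\int_{E_j}K(z,x)\chi_{\{|z-x|>2r_j\}}\,w(x)\,dx.
\]
By (\ref{move}), (\ref{theta}) and (\ref{regular}),
\[
\int_{E^c}|V-U|\,w\leq C\sum_j|\alpha_j|\,\Theta w(y_j,r_j)\leq Cm.
\]
For $x\in E_j$ we have $B(x,2r_j)\supset B_j$, and hence $v_*(x,2r_j)\leq v(y_j)$. Therefore, for $g\in L^2(w)$,
\[
\Bigl|\int Ug\,w\Bigr|\leq\sum_j\frac{|\alpha_j|v(y_j)}{w(E_j)}\int_{E_j}\N(gw)\,w=\lambda\int_E\N(gw)\,w,
\]
so that $\|U\|_{L^2(w)}\leq D\lambda\,w(E)^{1/2}$. Chebyshev's inequality gives $w(\{|V|>(1+D)\lambda\})\leq Cm/\lambda$, as required.

\medskip

For the second part, define for a finite measure $\mu$
\[
\Nt\mu(x)=\sup_{0<a<b}\frac1{v_*(x,a)}\Bigl|\int\phi_{x,a,b}\,d\mu\Bigr|.
\]
By (\ref{average}) and (\ref{theta}), $\Nt g\leq\N g\leq\Nt g+CM_wg$. Since $\phi_{x,a,b}$ is continuous and compactly supported, Fatou's lemma reduces the problem to the weak type estimate for $\Nt\mu$ with $\mu=\sum\alpha_j\delta_{y_j}$ a finite sum. We apply the construction with $m_j=|\alpha_j|$ and put
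\[
\varphi_j=\frac{\alpha_j}{w(\widehat B_j)}\chi_{\widehat B_j},\qquad\varphi=\sum_j\varphi_j,\qquad\beta_j=\alpha_j\delta_{y_j}-\varphi_jw.
\]
Let $\hat r_j$ be the radius of $\widehat B_j$. For $x\in E_j$ we have $\widehat B_j\subset B(x,2\hat r_j)\subset3\widehat B_j$. It follows that $\int|\varphi g|\,w\leq C\lambda\int_EM_w(gw)\,w$, and so $\|\varphi\|_{L^2(w)}\leq C\lambda\,w(E)^{1/2}$. This yields $w(\{\Nt(\varphi w)>D\lambda\})\leq Cm/\lambda$. It remains to show that
\begin{equation}\label{bad}
\int_{B_j^c}\Nt\beta_j\ w\leq C(1+D)\,m_j.
\end{equation}

Let $x\notin3\widehat B_j$ and $t=|x-y_j|$. Only $a\leq2t$ contributes to $\Nt\beta_j(x)$, and then $v_*(x,a)\geq c\,t^{-d}w(B(y_j,2t))$. As $\beta_j$ has total mass zero, (\ref{holder}) gives
\[
\Nt\beta_j(x)\leq Cm_j\,\frac{(\hat r_j/t)^\delta}{w(B(y_j,2t))}.
\]
Summing over dyadic annuli, the complement of $3\widehat B_j$ contributes at most $Cm_j$ to (\ref{bad}). Next, by the Cauchy-Schwarz inequality,
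\[
\int_{3\widehat B_j}\Nt(\varphi_jw)\,w\leq D\,w(3\widehat B_j)^{1/2}\|\varphi_j\|_{L^2(w)}\leq CDm_j.
\]
Finally, if $x\in3\widehat B_j$, only $a\leq3\hat r_j$ contributes to $\Nt\delta_{y_j}(x)$, and then $v_*(x,a)\geq c\,w(\widehat B_j)/|\widehat B_j|$. By (\ref{doubling}),
\[
\int_{3\widehat B_j\setminus B_j}\Nt\delta_{y_j}\ w\leq C\frac{|\widehat B_j|}{w(\widehat B_j)}\int_{3\widehat B_j\setminus B_j}\frac{w(x)}{|x-y_j|^d}\,dx\leq C.
\]
This proves (\ref{bad}).
\end{proof}

\bigskip

We turn to the necessity of the testing condition. The first step is to show that (\ref{weak}) survives when the kernel is truncated at a radius that depends on the variable of integration.

\begin{lemma}\label{sampling}
Let $T$ be finite, let $r:\real^d\to(0,\infty)$ be measurable with finitely many values, and let $h\in L^1(\real^d)$ have compact support. Then the function
\[
U(z)=\int K(z,x)\chi_{\{|z-x|>r(x)\}}\,h(x)\,dx
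\]
satisfies
\[
w(\{|U|>\lambda\})\leq\frac{C(1+\|T\|)}\lambda\int|h(x)|\,v_*(x,r(x))\,dx.
\]
\end{lemma}

\begin{proof}
Call the last integral $I$ and assume that it is finite. Partition the support of $h$ into finitely many sets $X_j$ such that $r$ has a constant value $r_j$ on $X_j$ and $X_j\subset B(y_j,r_j)$. Discard those on which $h=0$ a.e. Put
\[
B_j=B(y_j,2r_j),\qquad m_j=v_*(y_j,2r_j),\qquad\alpha_j=\int_{X_j}h.
\]
Then $\sum m_j\int_{X_j}|h|\leq I$, $0<m_j<\infty$ and $\Theta w(y_j,r_j)\leq Cm_j$. Let $a_j$ be the characteristic function of $B_j\cap\{v\leq2m_j\}$, normalized to have integral $1$, and let $b_j=\chi_{(2B_j)^c}\,Ta_j$. From (\ref{move}) and the kernel estimates we get
\begin{equation}\label{three}
\Bigl\|U-\sum_j\alpha_jb_j\Bigr\|_{L^1(w)}\leq CI,\qquad\int|b_j|^2w\leq Cm_jr_j^{-d},\qquad w(2B_j)\leq Cm_jr_j^d.
\end{equation}
So it suffices to estimate $\sum\alpha_jb_j$, where we omit the terms with $\alpha_j=0$.

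The union of the balls $2B_j$ may be too large to be discarded. We therefore keep only a random sample of the terms. Let $p_j=\min\{1,|\alpha_j|/(\lambda r_j^d)\}$, and let $\xi_j$ be independent random variables, equal to $1/p_j$ with probability $p_j$ and to $0$ otherwise. Set
\[
f=\sum_j\xi_j\alpha_ja_j,\qquad Z=\bigcup_{\xi_j\neq0}2B_j,\qquad Y=\sum_j(\xi_j-1)\alpha_jb_j.
\]
Outside $Z$ we have $\sum\alpha_jb_j=Tf-Y$. Now $\E\int|f|v\leq2I$, and by (\ref{three}) and independence
\[
\E\,w(Z)\leq C\sum_jp_jm_jr_j^d\leq\frac{CI}\lambda,\qquad\E\int|Y|^2w\leq C\sum_{p_j<1}\frac{|\alpha_j|^2m_j}{p_jr_j^d}\leq C\lambda I.
\]
Consequently
\[
w\Bigl(\Bigl\{\Bigl|\sum_j\alpha_jb_j\Bigr|>2\lambda\Bigr\}\Bigr)\leq\E\bigl[w(Z)+w(\{|Tf|>\lambda\})+w(\{|Y|>\lambda\})\bigr]\leq\frac{C(1+\|T\|)I}\lambda.\qedhere
\]
\end{proof}

\bigskip

A weak type estimate can be dualized only after an exceptional set has been removed. Part a) of Proposition \ref{key} shows that the removal does no harm.

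\begin{lemma}\label{expo}
Let $T$ be finite and $N=1+\|T\|$. For every cube $Q$ and every $A\geq1$,
\[
w(\{x\in Q:\N(w\chi_Q)(x)>A\})\leq Ce^{-cA/N}w(Q).
\]
\end{lemma}

\begin{proof}
Let $u=w\chi_Q$ and let $E_0$ be the set in the statement. We may assume that $u(E_0)>0$. By (\ref{apriori}), $\N u$ is finite $w$-a.e. For $w$-a.e. $x\in E_0$ we can choose measurably a rational $r(x)$ with
\[
\frac{|T^t_{r(x)}u(x)|}{v_*(x,r(x))}\geq\frac13\,\N u(x).
\]
Take $E\subset E_0$, with $u(E)\geq u(E_0)/2$, on which $r$ has finitely many values, and put $r=1$ off $E$. Let $U$ be the function of Lemma \ref{sampling} for
\[
h(x)=\frac{\epsilon(x)\,u(x)\,\chi_E(x)}{v_*(x,r(x))\,\N u(x)},
\]
where $|\epsilon(x)|=1$ and $\epsilon(x)T^t_{r(x)}u(x)\geq0$. By that lemma,
\begin{equation}\label{Uweak}
u(\{|U|>\lambda\})\leq\frac{\beta\,u(E)}\lambda,\qquad\beta=\frac{CN}A.
\end{equation}
By Fubini's theorem,
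\[
\int U\,u=\int h(x)\,T^t_{r(x)}u(x)\,dx\geq\frac{u(E)}3.
\]

The pair $(u,v)$ satisfies (\ref{normal}). Given a measurable set $Z$, we apply Proposition \ref{key} a) to this pair and to $f=\chi_Z$. Since $\N u\geq1$ on $E$, we find
\[
\Bigl|\int_ZU\,u\Bigr|\leq\int_E\frac{\N(\chi_Zu)}{\N u}\,u\leq2\int_EG\,u\leq C_1\,u(E)^{1/2}u(Z)^{1/2},
\]
with $C_1\geq1$. We take $Z=\{|U|>\lambda_0\}$ with $\lambda_0=36C_1^2\beta$. By (\ref{Uweak}) the right-hand side is at most $u(E)/6$. Hence
\[
\frac{u(E)}6\leq\int_{Z^c}|U|\,u\leq\int_0^{\lambda_0}\min\Bigl\{u(Q),\frac{\beta u(E)}\lambda\Bigr\}\,d\lambda=\beta\,u(E)\Bigl(1+\log\frac{36C_1^2\,u(Q)}{u(E)}\Bigr).
\]
This says that $u(E)\leq Ce^{-1/(6\beta)}u(Q)$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to prove (\ref{equiv}) for scalar operators. Suppose first that $T$ is finite, so that $N=1+\|T\|<\infty$. Lemma \ref{expo} gives $\test_q\leq CN$ for every $q$. Lemma \ref{cover} and Proposition \ref{key} b) give $N\leq C(1+\test_2)$, which settles the case $q\geq2$. If $q<2$, write $1/2=\theta/q+(1-\theta)/4$. By H\"older's inequality,
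\[
N\leq C+C\,\test_q^\theta\,\test_4^{1-\theta}\leq C+C\,\test_q^\theta N^{1-\theta},
\]
and therefore $N\leq C(1+\test_q)$. For a general $T$, (\ref{limit}) shows that $\test_q$ is the supremum of the testing constants of the operators $T^{(L)}$. So (\ref{equiv}) follows from Lemma \ref{cotlar}.

Now drop (\ref{normal}), and assume that $|K(x,y)|\geq c|x-y|^{-d}$ and $\|T\|<\infty$. Let $y$ satisfy (\ref{regular}) and $v(y)<\infty$. Let $f_\varepsilon$ be the characteristic function of $B(y,\varepsilon)\cap\{v<v(y)+\varepsilon\}$, normalized to have integral $1$. As $\varepsilon\to0$, $Tf_\varepsilon(x)\to K(x,y)$ for $x\neq y$. By (\ref{weak}) and Fatou's lemma,
\[
w(B(y,t))\leq w(\{|K(\cdot,y)|>ct^{-d}\})\leq C\|T\|\,v(y)\,t^d
\]
for all $t>0$. Thus $[w,v]\leq C\|T\|$, and the second assertion follows from the first.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{corrected}]
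Let $v=Mw+T^t_\sharp w$. If $y\in B(x,r)$, then (\ref{move}), used at the radii $r$ and $s$, gives
\[
|T^t_{r,s}w(x)|\leq|T^t_{r,s}w(y)|+CMw(y)\leq Cv(y).
\]
Hence $\N^{(L)}w\leq\N w\leq C$. By Proposition \ref{key} a) and Lemma \ref{cover}, $\|T^{(L)}\|\leq C$ for all $L$. Lemma \ref{cotlar} concludes the proof.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{equivalences}]
Lemma \ref{cotlar} compares i) and ii). Quantity iv) is at least $\test_p$, and by Kolmogorov's inequality iii) is at least $c\,\test_{1/2}$. In view of Theorem \ref{main}, it remains to bound iii) and iv) by $CN$, where $N=1+\|T\|$. By Lemma \ref{cotlar} and (\ref{limit}) we may assume that $T$ is finite.

Theorem \ref{main} and Proposition \ref{key} b) give the bound for iv) when $p=2$. Lemma \ref{cover} then gives it for iii), and interpolation covers $1<p<2$. For $p>2$ it suffices to bound the linear operators
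\[
Sf(x)=\frac{T^t_{r(x)}(fw)(x)}{v_*(x,r(x))},
\]
where $r$ has finitely many values. The transpose of $S$ with respect to $w$ sends $g$ to the function $U$ of Lemma \ref{sampling} with $h(x)=g(x)w(x)/v_*(x,r(x))$. So it maps $L^1(w)$ into $L^{1,\infty}(w)$, and also $L^2(w)$ into itself, with norms at most $CN$. Interpolation and duality give the result.

For the last assertion, with $T$ general again, note that (\ref{regular}) implies $|T^tg|/v\leq\N g+C|g|/v$ a.e. Since $w\leq v$, iii) yields (\ref{dual}), and iv) yields $\|T^t(gw)/v\|_{L^{p'}(w)}\leq CN\|g\|_{L^{p'}(w)}$. This is the dual form of (\ref{cup}).
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{radial}]
Let $w(z)=w_0(|z|)$, and let $x=Re$ with $R>0$ and $|e|=1$. Put
\[
k(y)=\frac{\Omega(y)}{|y|^d},\qquad\gamma(e)=\int_{\{\theta\in\mathbb S^{d-1}:\ \theta\cdot e>0\}}\Omega(\theta)\,d\theta.
\]
Since $T^t_{r,s}w(0)=0$, (\ref{move}) shows that $|T^t_{r,s}w(x)|\leq CMw(x)$ if $r\geq R/10$. We claim that for $0<r<s\leq R/10$
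\begin{equation}\label{radialformula}
T^t_{r,s}w(x)=\gamma(e)\int_{r<|\sigma|\leq s}\frac{w_0(R+\sigma)}\sigma\,d\sigma+O(Mw(x)).
\end{equation}

To see this we flatten the spheres. For $y=\sigma e+y'$, with $y'\perp e$ and $|y|<R/4$, let
\[
\Phi(y)=\bigl(\sqrt{(R+\sigma)^2-|y'|^2}-R\bigr)e+y'.
\]
This is a diffeomorphism whose image contains $\overline B(0,R/10)$. Its Jacobian is $1+O(|y|/R)$ and is at least $1$. Also, $|\Phi(y)-y|\leq4|y|^2/(3R)$ and $w(x+\Phi(y))=w_0(R+\sigma)$. In particular, the averages of $w_0(R+y\cdot e)$ over the balls $|y|<t\leq R/4$ are at most $CMw(x)$. So are the averages of $w_0(R+\sigma)$ over the intervals $|\sigma|<t\leq R/10$.

We substitute $z=x+\Phi(y)$ in $T^t_{r,s}w(x)$. The kernel times the Jacobian is $k(y)+O(R^{-1}|y|^{1-d})$, and the region of integration differs from $\{r<|y|\leq s\}$ only where $|y|\sim r$ or $|y|\sim s$. Up to an error $O(Mw(x))$ we are left with
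\[
\int_{r<|y|\leq s}k(y)\,w_0(R+y\cdot e)\,dy=\int_{-s}^s\bigl(\psi(\sigma/r)-\psi(\sigma/s)\bigr)\frac{w_0(R+\sigma)}\sigma\,d\sigma.
\]
Here we have used polar coordinates, with $\psi(t)=\int_{\{0<\theta\cdot e<t\}}\Omega$ for $t>0$ and $\psi(t)=-\int_{\{t<\theta\cdot e<0\}}\Omega$ for $t<0$. We have $|\psi(t)|\leq C|t|$, and $\psi(t)=\gamma(e)$ for $|t|\geq1$ because $\Omega$ has mean zero. This proves (\ref{radialformula}).

If $\Omega$ is even, then $\gamma=0$. So $T^t_\sharp w\leq CMw$ a.e., and Theorem \ref{corrected} gives the conjectured inequality.

If $\Omega$ is not even, its odd part defines a non-zero operator, with Fourier multiplier $-i\pi\gamma(\xi/|\xi|)$. Hence $|\gamma|\geq c$ on a spherical cap $\Sigma$. We now use the weights of \cite{RT} (see \cite[Proposition 4]{CS} with $d=1$), after a translation. For each large $n$ there is a weight $w_0$ on $\real$, supported in $[20,21]$ and of integral $1$, whose Hilbert transform satisfies $|Hw_0|\geq cn\,Mw_0$ on a set $Y\subset[20,21]$ with $w_0(Y)\geq c$.

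A sphere meets a cube of side $t$ in a set of area at most $Ct^{d-1}$, so $Mw(x)\leq CMw_0(R)$. Taking $s=R/10$ and $r\to0$ in (\ref{radialformula}), we get $T^t_\sharp w\geq(cn-C)Mw$ a.e. on $\{Re:R\in Y,\ e\in\Sigma\}$. This set carries a fixed proportion of $w(\real^d)$. Take $v=Mw$ and test on a cube containing the support of $w$. By (\ref{regular}), $\test_1\geq cn-C$, and Theorem \ref{main} gives $\|T\|_{Mw,w}\to\infty$ as $n\to\infty$.
\end{proof}

\section{The pointwise inequality}

The idea is to group the scales according to the size of $v_*$. Where $v_*$ is about $2^k$, the weight $w$ behaves like a function bounded by $2^k$, and the unweighted $L^2$ theory applies. The oscillations of $f$ that matter for different values of $k$ are almost orthogonal. What is left of $f$ is essentially constant and can be taken out of the integral.

\begin{proof}[Proof of Proposition \ref{key}]
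Let $L$ be as in the definition of a finite operator. In this proof $\|\cdot\|_w$ is the norm of $L^2(w)$, and $\langle f\rangle_Q=w(Q)^{-1}\int_Qfw$, which we take to be $0$ if $w(Q)=0$.

\bigskip

\textbf{The levels of $v$.} For $k\in\mathbb Z$ let $F_k$ be the support of the measure $\chi_{\{v\leq2^k\}}\,dx$. Let $\rho_k(x)=\dist(x,F_k)$, which is infinite if $F_k$ is empty. The sets $F_k$ are closed and increase with $k$, and
\begin{equation}\label{levels}
v_*(x,r)<2^k\ \Longrightarrow\ \rho_k(x)<r\ \Longrightarrow\ v_*(x,r)\leq2^k.
\end{equation}
The open set $\{Mw>2^k\}$ meets $\{v\leq2^k\}$ in a null set, so $Mw\leq2^k$ everywhere on $F_k$. It follows that $\rho_k(x)\to\infty$ as $k\to-\infty$, that $w\leq2^k$ a.e. on $F_k$, and that
\begin{equation}\label{growth}
\Theta w(x,r)\leq C2^k\qquad\mbox{whenever }\rho_k(x)\leq Cr.
\end{equation}

\bigskip

\textbf{Splitting a truncation into layers.} Let $\Lambda=20\sqrt d$. We say that $(k,a,b)$ is \emph{admissible} at $x$ if
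\[
0<a<b,\qquad\Lambda\rho_k(x)\leq a,\qquad\Lambda b\leq\min\{\rho_{k-1}(x),2^L\}.
\]
In that case (\ref{levels}) and (\ref{average}) give
\begin{equation}\label{upper}
\Bigl|\int\phi_{x,a,b}\,g\Bigr|\leq2^k\N g(x).
\end{equation}
Conversely, we claim that for $x\in\supp w$
\begin{equation}\label{layers}
\N g(x)\leq CM_wg(x)+C\sup\ 2^{-k}\Bigl|\int\phi_{x,a,b}\,g\Bigr|,
\end{equation}
where the supremum is over the triples admissible at $x$.

Indeed, it suffices to consider $r<s\leq2^L$ with $v_*(x,r)<\infty$. Let $2^{k_0-1}\leq v_*(x,r)<2^{k_0}$, so that $\rho_{k_0}(x)<r$. Then $(r,s]$ is the disjoint union of the finitely many non-empty intervals
\[
(r_k,s_k]=(r,s]\cap(\rho_k(x),\rho_{k-1}(x)],\qquad k\leq k_0.
\]
By (\ref{growth}) and (\ref{theta}), $\Theta g(x,r_k)\leq C2^kM_wg(x)$. If $s_k\leq\Lambda^2r_k$, then $|T^t_{r_k,s_k}g(x)|\leq C2^kM_wg(x)$. Otherwise $(k,a,b)=(k,\Lambda r_k,s_k/\Lambda)$ is admissible, and $T^t_{r_k,s_k}g(x)$ differs from $\int\phi_{x,a,b}\,g$ by at most $C2^kM_wg(x)$. Since $\sum_{k\leq k_0}2^k\leq4v_*(x,r)$, the claim follows.

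\bigskip

\textbf{The dyadic decomposition.} Let $\omega$ be uniformly distributed in $[0,2^L)^d$. Let $\mathcal D^\omega$ consist of the translates by $\omega$ of the standard dyadic cubes of side $\ell(Q)\leq2^L$. We fix $\omega$ for the moment and omit it from most of the notation.

The \emph{level} of $Q\in\mathcal D^\omega$ is the least $k$ such that $3Q$ meets $F_k$, or $+\infty$ if there is none. The level of a cube is at least that of its parent. Let $\mathcal S_k$ be the family of maximal cubes of level at least $k$. It is a partition of $\real^d\setminus F_{k-1}$. Define $\Pi_kf=\langle f\rangle_Q$ on $Q\in\mathcal S_k$ and $\Pi_kf=f$ on $F_{k-1}$. Each cube of $\mathcal S_{k+1}$ lies in a cube of $\mathcal S_k$, so the $\Pi_k$ are orthogonal projections in $L^2(w)$ with increasing ranges. Therefore
\begin{equation}\label{orth1}
f_k:=\Pi_{k+1}f-\Pi_kf\qquad\mbox{satisfy}\qquad\sum_k\|f_k\|_w^2\leq\|f\|_w^2.
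\end{equation}

Let $\mathcal W_k\subset\mathcal S_{k+1}$ be the family of cubes of level greater than $k$ that have a parent of level exactly $k$. No cube belongs to two of these families. For $z\in W\in\mathcal W_k$,
\begin{equation}\label{whitney}
\ell(W)\leq\rho_k(z)\leq4\sqrt d\,\ell(W),\qquad\mbox{and hence}\qquad\Theta w(z,\ell(W))\leq C2^k.
\end{equation}
Put $X_k=F_k\cup\bigcup_{W\in\mathcal W_k}W$.

Let $\Delta_Qf=\sum_{Q'}(\langle f\rangle_{Q'}-\langle f\rangle_Q)\chi_{Q'}$, the sum being over the children of $Q$, and define
\[
h_k=\sum_{j\geq0}2^{-j\delta}h_{k,j},\qquad h_{k,j}=\sum_{W\in\mathcal W_k}\ \sum_{Q\subset W,\ \ell(Q)=2^{-j}\ell(W)}|\Delta_Qf|.
\]
The cubes $Q$ occurring in $h_{k,j}$ are disjoint, and for fixed $j$ a given cube occurs for at most one $k$. Hence $\sum_k\|h_{k,j}\|_w^2\leq\sum_Q\|\Delta_Qf\|_w^2\leq\|f\|_w^2$. By Minkowski's inequality,
\begin{equation}\label{orth2}
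\sum_k\|h_k\|_w^2\leq C\|f\|_w^2.
\end{equation}

Now let $(k,a,b)$ be admissible at $x\in\supp w$, and write $\phi=\phi_{x,a,b}$. Let $\ell$ be the power of $2$ in $[4b,8b)$. It is at most $2^L$ and does not depend on $\omega$. We observe that
\begin{equation}\label{exact}
\mbox{every }R\in\mathcal D^\omega\mbox{ of side }\ell\mbox{ that meets }\overline B(x,2b)\mbox{ has level exactly }k.
\end{equation}
In fact, let $z\in R\cap\overline B(x,2b)$. On the one hand, $3R\subset\overline B(z,2\sqrt d\,\ell)\subset B(x,\Lambda b)$, which misses $F_{k-1}$. On the other hand, $3R\supset B(z,\ell)$, which meets $F_k$ because $\rho_k(z)<3b$.

It follows from (\ref{exact}) that $\overline B(x,2b)\subset X_k\setminus F_{k-1}$. This ball contains $x$ and the support of $\phi$. We split $\int\phi fw$ into a coarse, a middle and a fine piece:
\[
\int\phi\,fw=\int\phi\,(\Pi_kf)\,w+\int\phi\,f_k\,w+\int\phi\,(f-\Pi_{k+1}f)\,w=I+I\!I+I\!I\!I.
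\]

\bigskip

\textbf{The fine piece.} For $h\geq0$ consider the Marcinkiewicz sum
\[
\mathcal J_kh(y)=\sum_{W\in\mathcal W_k}\frac{\ell(W)^\delta}{(\ell(W)+\dist(y,W))^{d+\delta}}\int_Wh\,w.
\]
If $g\geq0$ and $z\in W\cap\supp w$, then by (\ref{theta}) and (\ref{whitney})
\[
\int\frac{\ell(W)^\delta\,g(y)w(y)}{(\ell(W)+\dist(y,W))^{d+\delta}}\,dy\leq C\,\Theta(gw)(z,\ell(W))\leq C2^kM_w(gw)(z).
\]
So $\int(\mathcal J_kh)\,g\,w\leq C2^k\int h\,M_w(gw)\,w$, and by duality
\begin{equation}\label{marc}
\|\mathcal J_kh\|_w\leq C2^k\|h\|_w.
\end{equation}

For $z\in W\in\mathcal W_k$ we have $\ell(W)\leq\rho_k(z)\leq a+|z-x|$. Hence (\ref{holder}) gives
\begin{equation}\label{osc}
|\phi(z)-\phi(z')|\leq C\frac{|z-z'|^\delta}{(\ell(W)+\dist(x,W))^{d+\delta}},\qquad z,z'\in W.
\end{equation}
The function $f-\Pi_{k+1}f$ vanishes on $F_k$. On $W\in\mathcal W_k$ it equals $\sum_{Q\subset W}\Delta_Qf$, with convergence in $L^2(w)$. Each $\Delta_Qf$ is supported in $Q$ and has $w$-mean zero. Applying (\ref{osc}) to each term, we obtain
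\[
|I\!I\!I|\leq C\,\mathcal J_kh_k(x).
\]

\bigskip

\textbf{The middle piece.} Here we use the boundedness of $T$ on $L^2(\real^d)$. Define
\[
g_k=f_k\,w\,\chi_{F_k}+\sum_{W\in\mathcal W_k}\frac{\chi_W}{|W|}\int_Wf_k\,w.
\]
Since $w\leq2^k$ a.e. on $F_k$ and $w(W)\leq C2^k|W|$, we have $\int|g_k|^2\leq C2^k\|f_k\|_w^2$. The function $f_kw-g_k$ vanishes on $F_k$ and has integral zero on each $W\in\mathcal W_k$. By (\ref{osc}) and (\ref{average}),
\[
|I\!I|\leq C\,\mathcal J_k|f_k|(x)+\Gamma_k(x),\qquad\Gamma_k(y):=\chi_{X_k}(y)\sup_{\rho_k(y)<r<s}|T^t_{r,s}g_k(y)|.
\]
On $F_k$ we have $\Gamma_k\leq T^t_\sharp g_k$. If $y,y'\in W\in\mathcal W_k$, the radii in the supremum exceed $\ell(W)$, so (\ref{move}) gives $\Gamma_k(y)\leq T^t_\sharp g_k(y')+CMg_k(y')$. Using once more the bounds for $w$ on $F_k$ and on $W$, we get
\begin{equation}\label{middle}
\|\Gamma_k\|_w^2\leq C2^k\int\bigl(T^t_\sharp g_k+Mg_k\bigr)^2\leq C\,4^k\|f_k\|_w^2.
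\end{equation}

We have shown that $|I\!I|+|I\!I\!I|\leq C2^kG^\omega(x)$, where
\[
G^\omega=\Bigl(\sum_k4^{-k}\bigl(\Gamma_k+\mathcal J_k(|f_k|+h_k)\bigr)^2\Bigr)^{1/2}.
\]
By (\ref{orth1}), (\ref{orth2}), (\ref{marc}) and (\ref{middle}), $\|G^\omega\|_w\leq C\|f\|_w$ for every $\omega$.

\bigskip

\textbf{The coarse piece.} Let $M^\omega f(z)=\sup_{z\in Q\in\mathcal D^\omega}\langle|f|\rangle_Q$ and $\bar f=(\E(M^\omega f)^2)^{1/2}$. By Doob's inequality, $\|\bar f\|_w\leq2\|f\|_w$. Suppose that to each $Q\in\mathcal D^\omega$ we have assigned a set $P(Q)\supset Q$, to be specified below, and put
\[
V^\omega(y)=\sup_{y\in Q\in\mathcal D^\omega}\langle|f|\rangle_Q\ \N(w\chi_{P(Q)})(y).
\]

Let $R^\omega\in\mathcal D^\omega$ be the cube of side $\ell$ that contains $x$. By (\ref{exact}) it lies in a cube $Q\in\mathcal S_k$. The function $\Pi_kf-\langle f\rangle_Q\chi_{P(Q)}$ vanishes on $R^\omega$. At a point $z\notin F_{k-1}$ its modulus is at most $M^\omega f(z)+M^\omega f(x)$. Together with (\ref{upper}) this gives
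\[
|I|\leq2^kV^\omega(x)+C\int_{a\leq|z-x|\leq2b}\chi_{\{z\notin R^\omega\}}\,\frac{M^\omega f(z)+M^\omega f(x)}{|z-x|^d}\,w(z)\,dz.
\]
The probability that $z\notin R^\omega$ is at most $C|z-x|/b$. By the Cauchy-Schwarz inequality in $\omega$, the expectation of the last integral is at most
\[
C\int_{a\leq|z-x|\leq2b}\Bigl(\frac{|z-x|}b\Bigr)^{1/2}\,\frac{\bar f(z)+\bar f(x)}{|z-x|^d}\,w(z)\,dz\leq C2^k\bigl(M_w(\bar fw)(x)+\bar f(x)\bigr).
\]
In the last step we summed over dyadic annuli and used (\ref{growth}).

\bigskip

\textbf{Putting the pieces together.} The number $\int\phi fw$ does not depend on $\omega$. We take expectations for each fixed admissible triple, and only then the supremum in (\ref{layers}). The result is that, on the support of $w$,
\begin{equation}\label{final}
\N(fw)\leq C\,G_0+C\,\E V^\omega,\qquad G_0=M_w(fw)+\E G^\omega+M_w(\bar fw)+\bar f,
\end{equation}
and $\|G_0\|_w\leq C\|f\|_w$.

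To prove a), take $P(Q)=\real^d$ for all $Q$. Then $\E V^\omega\leq\bar f\,\N w$, and we can take $G=CG_0$.

To prove b) we use the usual principal cubes of $|f|$. The cubes of side $2^L$ are principal. If $P$ is principal, so are the maximal $P'\subset P$ with $\langle|f|\rangle_{P'}>2\langle|f|\rangle_P$. The parts of the principal cubes $P$ not covered by these $P'$ are disjoint and have measure at least $w(P)/2$. Therefore
\[
\sum_P\langle|f|\rangle_P^2\,w(P)\leq2\|M^\omega f\|_w^2\leq8\|f\|_w^2.
\]
Let $P(Q)$ be the smallest principal cube containing $Q$. Then $\langle|f|\rangle_Q\leq2\langle|f|\rangle_{P(Q)}$, and
\[
\|V^\omega\|_w^2\leq4\sum_P\langle|f|\rangle_P^2\int_P\N(w\chi_P)^2\,w\leq32\,\test_2^2\,\|f\|_w^2.
\]
Inserting this in (\ref{final}) completes the proof of Proposition \ref{key}.
\end{proof}

\section{Final remarks.}

\noindent\textbf{The infimum in the testing condition.} Estimate (\ref{equiv}) becomes false if $v_*(x,r)$ is replaced by $v(x)$ in the definition of $\N$. For $v=w\in A_1$ and $q=1$, the classical $L\log L$ estimates bound the modified testing integral by
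\[
\int_QT^t_\sharp(w\chi_Q)\leq C\int_QM(w\chi_Q)\leq C[w]_{A_1}w(Q).
\]
However, Lerner, Nazarov and Ombrosi \cite{LNO} showed that $\|H\|_{w,w}$ can be of order $[w]_{A_1}\log[w]_{A_1}$.

\bigskip

\noindent\textbf{Degenerate kernels.} Without some lower bound on the kernel, the term $[w,v]$ cannot be removed from the left-hand side of (\ref{equiv}). Let $R_1$ be the first Riesz transform in the plane. Take $v=1$ on $(0,\varepsilon)\times(0,1)$ and $v=\infty$ elsewhere, and $w=\varepsilon^{-1}\chi_{(0,\varepsilon)\times(2,3)}$. The kernel is $O(\varepsilon)$ between the two rectangles, so $\|R_1\|_{v,w}\leq C\varepsilon$, while $[w,v]\geq c$. For such operators Theorem \ref{main} decides (\ref{weak}) within the class $A_1$, which is the setting of Conjecture \ref{conj}, and makes no claim outside it.

\bigskip

\noindent\textbf{The known counterexamples.} The weights $w_N$ that \cite{CS} associates with $T^t$ have compact support and total mass $1$, and satisfy $|T^tw_N|\geq cN\,Mw_N$ on a set of $w_N$-measure at least $c$. The counterexample given there is the restriction of $w_N$ to a suitable level set. Theorem \ref{main} shows that no restriction is needed, since $\|T\|_{Mw_N,w_N}\geq cN-C$. In particular, the weak type estimate for these weights noted in the last section of \cite{CS} cannot be uniform in $N$.

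\bigskip

\noindent\textbf{Other symmetries.} Theorem \ref{corrected} proves the inequality of Conjecture \ref{conj} whenever a symmetry forces $T^t_\sharp w\leq CMw$. For example, if $w$ does not depend on $x_1$, all the truncations of $R_1w$ vanish. So $\|R_1\|_{Mw,w}\leq C$, however irregular $w$ may be in the remaining variables.

\end{document}
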